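# Uniqueness and Non-uniqueness of Spatially Homogeneous Solutions for Two-Dimensional Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Navier–Stokes equations on the plane with random data whose law is invariant under translations. We prove that the homogeneous solution with finite mean energy and enstrophy is unique when the curl of the data has an exponential moment and the data have a stretched exponential moment. This covers Gaussian initial fields and homogeneous white-in-time forcing. The main ingredient is the exponential integrability of the coefficient in a Gronwall inequality, which we derive from Lyapunov functionals of the vorticity. We also show that polynomial moments do not suffice. There is a smooth homogeneous force, all of whose derivatives have finite moments of every order, that drives two smooth solutions from rest to different mean energies. The vorticity in this example misses exponential integrability by an arbitrarily small power.

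**Keywords:** Navier–Stokes equations, homogeneous statistical solution, exponential integrability, infinite volume limit, non-uniqueness

## 1. Introduction and main idea

The two-dimensional Navier–Stokes equations are globally well-posed when the total energy is finite, also under random forcing [13]. The same is true for bounded data [11, 12, 18]. Neither theory covers homogeneous turbulence, in which the velocity is a random field with translation-invariant law. A typical such field, for instance a Gaussian field with decaying correlations, has infinite energy, unbounded velocity and unbounded vorticity.

The purpose of this paper is to decide whether the data determine the solution in this setting. We consider

$$du=\big(\Delta u-\mathcal P\operatorname{div}(u\otimes u)+f\big)dt+dW,\qquad \operatorname{div}u=0,\qquad u(0)=u_0 \tag{1.1}$$

on $[0,T]\times\mathbb R^2$. Here $\mathcal P$ is the Leray projector, the viscosity has been scaled to one, and $W$ is a Wiener process that may vanish.

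Vishik and Fursikov [16] constructed homogeneous solutions with finite mean energy by compactness. See also Foias and Temam [10], and Basson [2] for white-in-time forcing. These constructions do not give uniqueness. As far as we know, uniqueness has remained open in two dimensions, even for Gaussian data. Deterministic results that allow growing velocities, such as [5] for the Euler equations, assume bounded vorticity.

We prove two results.

- If the curl of the data has an exponential moment and the data have a stretched exponential moment, there is exactly one homogeneous solution. It is the limit of the solutions in large periodic boxes (Theorem 4.1).
- Uniqueness fails if only polynomial moments are assumed, even for smooth solutions (Theorem 4.2).

The counterexample uses a force. We do not decide whether one exists with $f=0$.

### 1.1. Notations and analytic tools

**1.** A family of random fields is *homogeneous* if its joint law is invariant under translations in $x$. For a homogeneous field $g$, put
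$$\langle g\rangle=\mathbb E\int_{[0,1]^2}g\,dx,\qquad \|g\|_p=\langle|g|^p\rangle^{1/p}.$$
We use $\|k*g\|_p\le\|k\|_{L^1}\|g\|_p$. We also use $\langle\operatorname{div}G\rangle=0$, which holds when $\|G\|_1+\|\operatorname{div}G\|_1<\infty$. A bound $\|g\|_p\le Cp^\alpha$ for all $p\ge2$ is equivalent to $\langle\exp(\delta|g|^{1/\alpha})\rangle<\infty$ for some $\delta>0$. Suprema in time are essential suprema.

**2.** Write $a^\perp=(-a_2,a_1)$, $a\odot b=a\otimes b+b\otimes a$ and $\omega=\operatorname{curl}u$. If $\operatorname{div}u=0$, then
$$\Delta u=\nabla^\perp\omega,\qquad u\cdot\nabla u=\omega u^\perp+\tfrac12\nabla|u|^2.$$
Interior elliptic regularity and scaling give
$$|u(x)|\le C\big(r^{-1}\|u\|_{L^2(B_r(x))}+r^{1/2}\|\omega\|_{L^4(B_r(x))}\big). \tag{1.2}$$

**3.** The Oseen kernel $K_t$ of $e^{t\Delta}\mathcal P\operatorname{div}$ is given by
$$K_t*F=e^{t\Delta}\operatorname{div}F+\int_t^\infty\nabla e^{s\Delta}\partial_i\partial_jF_{ij}\,ds. \tag{1.3}$$
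Consequently,
$$|K_t(x)|\le C(\sqrt t+|x|)^{-3},\qquad \mathcal P\operatorname{div}F=K_1*F-\Delta\int_0^1K_s*F\,ds. \tag{1.4}$$

For $t\le1$ and large $|x|$, the kernel $K_t(x)$ agrees with third derivatives of $-\frac1{2\pi}\log|x|$ up to a Gaussian error. Identify vectors with complex numbers, and let $a$ be supported in $B_1(y)$. Taylor's formula then gives, for $0<t\le1$, $|x-y|\ge4$ and $|x'-x|\le1$,
$$-K_t*(a\odot b)(x')=\overline{\frac2\pi(x-y)^{-3}\int ab}+O\Big(|x-y|^{-4}\int|a||b|\Big). \tag{1.5}$$

**4.** The data $\mathcal D=(u_0,f,W)$ are homogeneous and divergence-free. The Wiener process $W$ is independent of $(u_0,f)$ and satisfies $\|W(1)\|_2+\|\operatorname{curl}W(1)\|_2<\infty$. We assume throughout that, for some $M\ge1$ and all $p\ge2$,
$$\|u_0\|_p+\|\operatorname{curl}u_0\|_p+\sup_t\big(\|f\|_p+\|\operatorname{curl}f\|_p\big)\le Mp^M. \tag{A}$$
The linear solution
$$z(t)=e^{t\Delta}u_0+\int_0^te^{(t-s)\Delta}(f\,ds+dW)$$
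then satisfies $\sup_t\|z\|_p\le Cp^M$.

A *homogeneous solution* is a field $u$ such that $(u,\mathcal D)$ is homogeneous and
$$\int_0^T\big(\|u\|_2^2+\|\nabla u\|_2^2\big)dt<\infty,\qquad u(t)=z(t)-\int_0^tK_{t-s}*(u\otimes u)\,ds. \tag{1.6}$$
We require $u$ to be adapted to a filtration for which $W$ is a Wiener process and $(u_0,f)$ is measurable at time zero. No energy inequality is assumed. The mild form excludes the trivial non-uniqueness caused by pressures linear in $x$.

### 1.2. Main idea

The difference $w$ of two solutions formally satisfies
$$\frac d{dt}\|w\|_2^2\le2\big\langle|\nabla u|\,|w|^2\big\rangle .$$
The coefficient is random and unbounded, so the Gronwall inequality does not apply. Ladyzhenskaya's inequality does not help, because it fails for the norms $\|\cdot\|_p$.

Cui, Hong and Liu [7] met such an inequality for stochastic Schrödinger equations. Building on [6], they showed with a Lyapunov functional that the coefficient is exponentially integrable, and then separated it from the error by Hölder's inequality. We follow this idea. Since the pressure is nonlocal, we apply Hölder's inequality at each time, with an exponent that depends on the error, as in Yudovich's argument [17].

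Convex functions of $\omega$ serve as Lyapunov functionals. Passing from $\omega$ to $\nabla u$ by the Calderón–Zygmund inequality would cost a factor $p$, which is too much. We reduce the loss to $\log p$. Viscosity controls the small scales. A local energy estimate, modelled on Zelik's [18], controls the large scales.

The threshold has a simple explanation. A strain of size $\lambda$ can amplify a perturbation by $e^{c\lambda t}$. If such strains have probability $e^{-\lambda^\theta}$, they occur at spacing $d\approx e^{\lambda^\theta/2}$. The pressure carries a perturbation across this distance with a loss $d^{-3}$. For $\theta<1$ the amplification exceeds the loss, and a perturbation can arrive from spatial infinity. A similar balance underlies the infinite volume results [3, 4] for Schrödinger equations.

Section 2 gives existence and moment bounds. Section 3 proves the stability estimate. Section 4 contains the two main theorems.

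## 2. Existence and regularity

### 2.1. Periodic approximations

We include the compactness construction of [16] in the form needed here. Let $Q_L=[0,L]^2$, and let $\mathcal P_L$ be the orthogonal projection of $L^2(Q_L)$ onto periodic divergence-free fields. Let $u^L$ be the periodic solution with data $\mathcal P_L\mathcal D$, which exists and is unique [13]. Let $X_L$ be uniform on $Q_L$ and independent of the data.

**Proposition 2.1.** *The laws of $(u^L,\mathcal D)(\cdot+X_L)$ are tight as $L\to\infty$, with $u^L$ taken in $L^2_{\rm loc}([0,T]\times\mathbb R^2)$. Every limit point is a homogeneous solution whose data have the law of $\mathcal D$.*

**Proof.** Let $g$ be homogeneous and divergence-free with $\|g\|_2<\infty$. We have $g-e^{s\Delta}g=\nabla^\perp\psi_s$ with $\psi_s$ homogeneous and square integrable. By the mean ergodic theorem, $e^{s\Delta}g$ converges as $s\to\infty$ to a field that is constant in $x$. Cutting off $\psi_s$ in a unit layer along $\partial Q_L$ produces a periodic divergence-free approximation of $g$. Since $\mathcal P_Lg$ is the best such approximation,
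$$L^{-2}\,\mathbb E\|g-\mathcal P_Lg\|^2_{L^2(Q_L)}\to0.$$
Hence the periodic linear solution $z^L$ satisfies $(z^L-z)(\cdot+X_L)\to0$ locally in mean square.

After translation by $X_L$, the fields $u^L$ and $z^L$ are homogeneous. The periodic energy identity bounds the integral in (1.6) for both, uniformly in $L$. By (1.4), the time derivative of $u^L-z^L$ is bounded in mean in $L^1_tH^{-4}_{\rm loc}$. The Aubin–Lions–Simon lemma [14] gives tightness.

The quadratic term converges in $L^1_{\rm loc}$ along a Skorokhod representation. By (1.4), the contribution of distant points to (1.6) is uniformly small in mean. So the equation passes to the limit.

A fixed translation changes the law of $X_L$ by $O(1/L)$ in total variation, so the limit is homogeneous. Finally, the increments of the translated $W$ after time $t$ are independent of the past, and this property survives the limit. ∎

### 2.2. A priori estimation of the vorticity

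**Lemma 2.1.** *Let $q=\|\operatorname{curl}W(1)\|_2^2$. Every homogeneous solution satisfies, for $p\ge2$ and almost every $t$,*
$$\|\omega(t)\|_p\le\|\operatorname{curl}u_0\|_p+\int_0^t\|\operatorname{curl}f\|_p\,ds+\sqrt{pqt}.$$

**Proof.** Let the subscript $\epsilon$ denote mollification in $x$, and put $g=\operatorname{curl}f$. Then
$$d\omega_\epsilon=(\Delta\omega_\epsilon-u\cdot\nabla\omega_\epsilon+r_\epsilon+g_\epsilon)dt+d\operatorname{curl}W_\epsilon,\qquad r_\epsilon=u\cdot\nabla\omega_\epsilon-\operatorname{div}(u\omega)_\epsilon .$$
The commutator lemma [8, Lemma II.1] states that $r_\epsilon\to0$ in $L^1(B_2)$, with a bound $C\|\nabla u\|_{L^2(B_3)}\|\omega\|_{L^2(B_3)}$. Dominated convergence gives $\int_0^T\|r_\epsilon\|_1dt\to0$.

Let $\beta\in C^2$ be convex with $\beta'$ and $\beta''$ bounded, and apply Itô's formula to $\beta(\omega_\epsilon)$. The transport term is $\operatorname{div}(u\beta(\omega_\epsilon))$, which has mean zero. The viscous term has nonpositive mean. Letting $\epsilon\to0$, we get
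$$\langle\beta(\omega(t))\rangle\le\langle\beta(\omega(0))\rangle+\int_0^t\Big\langle\beta'(\omega)g+\frac q2\beta''(\omega)\Big\rangle ds. \tag{2.1}$$

Let $\chi$ be an even cutoff, nonincreasing on $[0,\infty)$ and equal to one near zero. Choose
$$\beta''(s)=p(p-1)|s|^{p-2}\chi(s/n),\qquad\beta(0)=\beta'(0)=0.$$
Then $\chi(s/n)|s|^p\le\beta(s)\le|s|^p$, so $\beta''\le p(p-1)\beta^{1-2/p}$. Multiplying by $\beta'$ and integrating gives $|\beta'|\le p\beta^{1-1/p}$.

Denote the right side of (2.1) by $Y(t)^p$. Hölder's inequality gives $Y'\le\|g\|_p+pq/(2Y)$. By comparison,
$$Y(t)\le Y(0)+\int_0^t\|g\|_p\,ds+\sqrt{pqt}.$$
Let $n\to\infty$. ∎

### 2.3. A priori estimation of the velocity

**Lemma 2.2.** *Every homogeneous solution satisfies $\sup_t\|u\|_p\le Cp^{12M}$ for all $p\ge2$.*

**Proof.** By Lemma 2.1 and (A), $\sup_t(\|\omega\|_p+\|z\|_p)\le Cp^M$. For dyadic $R\ge1$, put
$$U_R=R^{-1}\|u\|_{L^2(B_R)},\qquad A_R=R^{-1/2}\big(\|\omega\|_{L^4(B_R)}+\|z\|_{L^4(B_R)}\big).$$
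Taking $r=R^{1/3}$ in (1.2) gives
$$\|u\|_{L^\infty(B_{6R})}\le CR^{2/3}(U_{8R}+A_{8R}). \tag{2.2}$$

Let $\varphi$ be a cutoff equal to one on $B_R$ and supported in $B_{2R}$, with $|\nabla\varphi|^2\le CR^{-2}\varphi$. The field $v=u-z$ starts from zero. In $B_{2R}$ it solves
$$\partial_tv-\Delta v+\omega u^\perp+\nabla\big(\tfrac12|u|^2+P_1+P_2\big)=0.$$
Here $P_1=(-\Delta)^{-1}\partial_i\partial_j(\varphi(\cdot/3)u_iu_j)$, and $P_2$ is the remaining pressure. They satisfy
$$\|P_1\|_{L^2}\le C\|u\|^2_{L^4(B_{6R})},\qquad|\nabla P_2|\le C\int_{|y|>3R}|y|^{-3}|u|^2dy.$$

By (1.6) and (2.2), $\varphi v$ almost surely solves a heat equation with source in $L^1_tL^2_x$. We may therefore test with $\varphi^2v$. Since $v\cdot u^\perp=v\cdot z^\perp$, we obtain
$$\frac d{dt}\|\varphi v\|_{L^2}\le C\Big(R^{-2}\|v\|_{L^2(B_{2R})}+\|\omega z\|_{L^2(B_{2R})}+R^{-1}\|u\|^2_{L^4(B_{6R})}+R\int_{|y|>3R}\frac{|u|^2}{|y|^3}dy\Big).$$

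Set
$$Y_R=\int_0^TU_R^2\,dt,\qquad D_R=1+\int_0^TA_{8R}^2\,dt,\qquad E_R=R^{-1/3}\sum_{k\ge1}2^{-k}Y_{2^kR}.$$
We use $\|u\|_{L^4}^2\le\|u\|_{L^\infty}\|u\|_{L^2}$ and (2.2), and integrate in time. This gives
$$\sup_tR^{-1}\|v\|_{L^2(B_R)}+Y_R^{1/2}\le C(D_R+E_R). \tag{2.3}$$

Let $X=\sum_RR^{-1/12}D_R\ge1$, so that $\|X\|_{L^p(\Omega)}\le Cp^{2M}$. We claim that, for a suitable constant $C_1$,
$$E_R\le XR^{1/12}\quad\text{whenever }R\ge(C_1X)^4.$$
By (1.6), $\sum_R\mathbb EE_R<\infty$. So the claim holds almost surely for all sufficiently large $R$. If it holds for every dyadic $R'>R$, then (2.3) gives $Y_{R'}\le CX^2R'^{1/6}$. Hence
$$E_R\le C_1X^2R^{-1/6}=XR^{1/12}\cdot C_1XR^{-1/4}.$$
Downward induction proves the claim.

At the smallest admissible $R$, (2.3) yields $\sup_t\|v\|_{L^2(B_1)}\le CX^6$. Now apply (1.2) with $r=1$. ∎

## 3. Exponential integrability and continuous dependence

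### 3.1. Exponential integrability property

In this section $u$ is a homogeneous solution such that, for some $\alpha\in[\frac12,1]$,
$$\sup_t\|\omega\|_p\le Cp^\alpha\quad\text{for all }p\ge2. \tag{3.1}$$
For $\alpha=1$ this says that the vorticity is exponentially integrable. The next lemma transfers this property to the Gronwall coefficient, with a logarithmic loss.

**Lemma 3.1.** *For an integer $p\ge3$, let $a=e^{\Delta/p}u$, $b=u-a$ and $\Gamma_p=2|\nabla a|+|b|^2$. Then*
$$\sup_t\|\Gamma_p\|_p\le Cp^\alpha\log p.$$

**Proof.** Since $\Delta u=\nabla^\perp\omega$, we have for $S\ge1$
$$b=-\int_0^{1/p}e^{s\Delta}\nabla^\perp\omega\,ds,\qquad \nabla a=\nabla e^{S\Delta}u-\int_{1/p}^S\nabla\nabla^\perp e^{s\Delta}\omega\,ds.$$
The first identity gives $\|b\|_{2p}^2\le Cp^{-1}\|\omega\|_{2p}^2\le Cp^\alpha$. The second gives
$$\|\nabla a\|_p\le CS^{-1/2}\|u\|_p+C\log(pS)\|\omega\|_p.$$
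Take $S=p^{24M}$ and use Lemma 2.2. ∎

### 3.2. Continuous dependence on initial data

**Theorem 3.1.** *Let $u$ satisfy (3.1). Let $u'$ be a homogeneous solution with the same $f$ and $W$, whose data also satisfy (A). Suppose that $(u,u')$ is homogeneous, and put $y=\|u-u'\|_2^2$ and $\ell=\log(1/y)$. Then $y$ is absolutely continuous and*
$$y'\le Cy\,\ell^\alpha\log\ell\qquad\text{almost everywhere on }\{0<y\le e^{-3}\}. \tag{3.2}$$
*In particular, $u(0)=u'(0)$ implies $u=u'$.*

**Proof.** Let $w=u-u'$ and $F_{ij}=u_iw_j+w_iu'_j$. Then
$$\partial_tw=\Delta w-\mathcal P\operatorname{div}F.$$
Lemma 2.2 bounds $\|w\|_4$ and $\|F\|_2$ uniformly in time.

After mollification, (1.3) shows that the pressure term is a $\|\cdot\|_2$-limit of gradients of homogeneous fields. It is therefore orthogonal to divergence-free homogeneous fields. Removing the mollification gives
$$\tfrac12y'+\|\nabla w\|_2^2=\langle F_{ij}\partial_jw_i\rangle=\langle u_iw_j\partial_jw_i\rangle,$$
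because $\langle u'\cdot\nabla|w|^2\rangle=0$.

Write $u=a+b$ as in Lemma 3.1. Integrate by parts in the term with $a$, and use Young's inequality in the term with $b$. This gives $y'\le\langle\Gamma_p|w|^2\rangle$. By Hölder's inequality and interpolation,
$$y'\le\|\Gamma_p\|_p\,y^{1-2/p}\|w\|_4^{4/p}\le Cp^\alpha(\log p)\,y^{1-2/p}.$$
Choosing $p=\lceil\ell\rceil$ proves (3.2). Since $\int^\infty d\ell/(\ell\log\ell)=\infty$, Osgood's lemma gives the last assertion. ∎

**Corollary 3.1.** *If (3.1) holds with $\alpha<1$, then for every $\delta\in(0,1)$,*
$$\sup_t\|u-u'\|_2\le C_\delta\|u(0)-u'(0)\|_2^{1-\delta}.$$

**Proof.** For large $\ell(0)$, integration of (3.2) gives $\ell(t)\ge\ell(0)-C\ell(0)^\alpha\log\ell(0)$. The remaining case follows because $y$ is bounded. ∎

## 4. Uniqueness and non-uniqueness

### 4.1. Uniqueness under exponential integrability

**Theorem 4.1.** *Assume (A).*

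1. *Suppose that one homogeneous solution satisfies $\sup_t\|\omega\|_p\le Cp$ for all $p\ge2$. Then there is a measurable map $\mathcal S$ such that every homogeneous solution with data of this law equals $\mathcal S(\mathcal D)$ almost surely. Moreover, $u^L(\cdot+X_L)$ converges in law to this solution.*
2. *Such a solution exists whenever*
$$\|\operatorname{curl}u_0\|_p+\sup_t\|\operatorname{curl}f\|_p\le Cp\quad\text{for all }p\ge2. \tag{B}$$

**Proof.** Let $u$ be the given solution. Let $u'$ be any homogeneous solution with data of the same law, possibly on another probability space. Couple the two so that the data coincide and $u,u'$ are conditionally independent given the data.

Translations carry conditional laws to conditional laws, so this coupling is homogeneous. The proof of Theorem 3.1 uses only the equation for $u-u'$ and the moment bounds of each marginal. Hence $u=u'$ almost surely.

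Two conditionally independent variables that coincide have the same Dirac conditional law. This defines $\mathcal S$. Convergence follows from Proposition 2.1, because the limit point is unique.

The second statement follows from Proposition 2.1 and Lemma 2.1. ∎

**Remark 4.1.** Suppose that $f=0$ and that $u_0$ is Gaussian with finite mean energy and enstrophy. Then (A) and (B) hold, and (3.1) holds with $\alpha=\frac12$. Theorem 4.1 and Corollary 3.1 therefore apply for every size of the data and of the noise $W$.

### 4.2. A localized amplifier

We use the following theorem of Vishik [15], in the compactly supported form of [1, Proposition 2.2]. Let $\mathrm{BS}$ denote the Biot–Savart operator.

*There are an integer $m\ge2$ and a smooth, compactly supported field $\Upsilon(x)=\upsilon(|x|)x^\perp$ such that the operator*
$$\zeta\mapsto-\Upsilon\cdot\nabla\zeta-\mathrm{BS}[\zeta]\cdot\nabla\operatorname{curl}\Upsilon,$$
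*acting on $m$-fold symmetric functions in $L^2(\mathbb R^2)$, has an eigenvalue $\mu_0$ with $\operatorname{Re}\mu_0>0$.*

Let $\mathcal H$ be the space of divergence-free fields in $L^2(\mathbb R^2)$.

**Lemma 4.1.** *There is a divergence-free $\Phi_0\in C_c^\infty(\mathbb R^2)$ such that $\mathcal Lw=\Delta w-\mathcal P\operatorname{div}(\Phi_0\odot w)$ has an eigenvalue with positive real part on $\mathcal H$.*

**Proof.** Work on the symmetric space above. The operator $\mathcal K\zeta=\mathrm{BS}[\zeta]\cdot\nabla\operatorname{curl}\Upsilon$ is compact. The operators $\mathcal M_\nu=\nu\Delta-\Upsilon\cdot\nabla$, $\nu\ge0$, generate contraction semigroups and converge as $\nu\to0$ on a common core. Their resolvents therefore converge strongly. It follows that
$$T_\nu(\mu)=I+(\mu-\mathcal M_\nu)^{-1}\mathcal K\longrightarrow T_0(\mu)$$
in norm, locally uniformly in $\operatorname{Re}\mu>0$.

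By analytic Fredholm theory, $T_0$ is invertible on a small circle around $\mu_0$. Suppose that $T_\nu$ were invertible on the whole disc for a sequence $\nu\to0$. The maximum principle would bound $T_\nu(\mu_0)^{-1}$ uniformly, and $T_0(\mu_0)$ would be invertible. This is false.

So for some $\nu>0$, the operator $\mathcal M_\nu-\mathcal K$ has an eigenfunction $\zeta$ with eigenvalue $\mu$ satisfying $\operatorname{Re}\mu>0$. Its velocity satisfies
$$w=-(\mu-\nu\Delta)^{-1}\mathcal P\operatorname{div}(\Upsilon\odot w),$$
and hence lies in $L^2$. Take $\Phi_0=\Upsilon/\nu$. ∎

We next build a flow that turns a uniform ambient field into an exponentially large far field. For a divergence-free $\Phi(t,x)$ with compact support and a bounded ambient field $h$, define the response $\xi$ and the complex number $\Sigma[h]$ by
$$\xi(t)=-\int_0^tK_{t-s}*\big(\Phi\odot(h+\xi)\big)ds,\qquad\Sigma[h]=\frac2\pi\iint\Phi\,(h+\xi)\,dx\,dt.$$
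The last product is complex multiplication, and $\Sigma$ is real-linear in $h$. By (1.5), $\Sigma[h]$ is the coefficient of the far field of $\xi$.

**Lemma 4.2.** *There are $\gamma,c_0,\rho,\tau_0>0$ with the following property. For $\tau\ge\tau_0$ and $0\le G\le c_0e^{\gamma\tau}$ there is a divergence-free $\Phi\in C_c^\infty((0,\tau)\times B_\rho)$, with each derivative bounded independently of $\tau$ and $G$, such that $|\Sigma[e_1]|=G$. Moreover, for every $\delta>0$ and every $h$,*
$$\sup_{t\le\tau}e^{-(\gamma+\delta)t}\|\xi(t)\|_{L^\infty}\le C_\delta\sup_{t\le\tau}e^{-(\gamma+\delta)t}\|h(t)\|_{L^\infty(B_\rho)}. \tag{4.1}$$

**Proof.** The operator $\mathcal L$ is a relatively compact perturbation of $\Delta$. It generates an analytic semigroup, and its spectrum off $(-\infty,0]$ is discrete. Let $\gamma>0$ be the largest real part of an eigenvalue. Let $\Pi$ be the spectral projection for the eigenvalues with real part $\gamma$, and let $E$ be its finite-dimensional range. Then
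$$\|e^{t\mathcal L}\|\le C_\delta e^{(\gamma+\delta/2)t},\qquad\|e^{t\mathcal L}(1-\Pi)\|\le Ce^{\gamma't}\quad\text{for some }0<\gamma'<\gamma.$$

*Upper bound.* All our fields $\Phi$ will be uniformly bounded. Each equals $\Phi_0$ on one time interval and vanishes eventually, with initial and final transitions of length at most $3$. The corresponding evolution operator from time $s$ to time $t$, composed with $\mathcal P\operatorname{div}$, has $L^2$ norm at most
$$C_\delta\big(1+(t-s)^{-1/2}\big)e^{(\gamma+\delta/2)(t-s)}.$$
Duhamel's formula gives (4.1) with $\|\xi\|_{L^2}$ on the left. Parabolic smoothing on unit time intervals upgrades this to $L^\infty$.

*Switching on.* Let $h=e_1$. Fix an eigenvalue $\mu$ with $\operatorname{Re}\mu=\gamma$ and an adjoint eigenfunction $\phi^*$. While $\Phi=\Phi_0$, the function $c(t)=(\xi(t),\phi^*)$ satisfies
$$c'=\mu c-b,\qquad b=(\partial_1\Phi_0,\phi^*).$$
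Take $\Phi=\sigma\Psi$ on $[0,1]$ and $\Phi=\Phi_0$ afterwards, with $\Psi\in C_c^\infty$ divergence-free. Then
$$c(1)=-\sigma\int_0^1(e^{t\Delta}\partial_1\Psi,\phi^*)\,dt+O(\sigma^2).$$
The Fourier multiplier in this formula is nonzero almost everywhere. So the integral is nonzero for some $\Psi$, and we can choose $\sigma$ with $c(1)\ne b/\mu$. Then also $c(2)\ne b/\mu$.

The value $c(2)$ depends continuously on $\Phi\in L^4_tL^\infty_x$. We may therefore smooth $\Phi$ in time on $[0,2]$, making it vanish near $t=0$, and keep $c(2)\neq b/\mu$. For large $t$ it follows that
$$\|\Pi\xi(t)\|_{L^2}\ge c_1e^{\gamma t},\qquad\|(1-\Pi)\xi(t)\|_{L^2}\le Ce^{\gamma't}. \tag{4.2}$$

*Switching off.* Replace $\Phi_0$ on $[\tau-2,\tau]$ by a field $\Xi$. This interval contributes $\Lambda_\Xi\xi(\tau-2)+O(1)$ to $\Sigma[e_1]$, where $\Lambda_\Xi:\mathcal H\to\mathbb C$ is bounded and real-linear. If $\Xi=\sigma\Psi$ for one time unit and then vanishes, we have
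$$\Lambda_\Xi\eta=\frac{2\sigma}\pi\int\Psi\tilde\eta\,dx+O(\sigma^2),\qquad\tilde\eta=\int_0^1e^{t\Delta}\eta\,dt.$$
If this integral vanishes for all $\Psi=\nabla^\perp\psi$ with $\psi\in C_c^\infty$, then $(\partial_1+i\partial_2)\tilde\eta=0$. An entire function in $L^2$ is zero, so $\eta=0$.

Thus each nonzero $\eta\in E$ admits a $\Xi$ with $\Lambda_\Xi\eta\ne0=\Lambda_0\eta$. Smoothing both $\Xi$ and $0$ in time gives two smooth transitions $\Xi,\Xi'$ from $\Phi_0$ to zero with $(\Lambda_\Xi-\Lambda_{\Xi'})\eta\ne0$. By compactness of the unit sphere of $E$, finitely many such pairs satisfy
$$\max|(\Lambda_\Xi-\Lambda_{\Xi'})\eta|\ge c_2\|\eta\|_{L^2}\quad\text{for all }\eta\in E.$$
The contribution to $\Sigma[e_1]$ before time $\tau-2$ is the same for all transitions. By (4.2), one of them gives $|\Sigma[e_1]|\ge c_0e^{\gamma\tau}$ when $\tau$ is large. Choose $\rho$ so that $B_\rho$ contains all the supports.

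*Tuning.* Multiply this field by $\vartheta(\sigma-t)$, where $\vartheta$ is a smooth step from $0$ to $1$ on $[0,1]$. As $\sigma$ runs from $0$ to $\tau+1$, the value $|\Sigma[e_1]|$ varies continuously from $0$ to at least $c_0e^{\gamma\tau}$. It therefore takes the value $G$. ∎

### 4.3. Non-uniqueness without exponential integrability

**Theorem 4.2.** *Let $\varepsilon,T>0$. There are smooth, jointly homogeneous, divergence-free fields $f,u_+,u_-$ on $[0,T]\times\mathbb R^2$ with the following properties.*

1. *Both $u_+$ and $u_-$ are homogeneous solutions with data $(0,f,0)$.*
2. *Each space-time derivative $g$ of $f$ or $u_\pm$, including the fields themselves, satisfies $\sup_t\|g\|_p\le M_gp^{M_g}$ for all $p\ge2$. In particular, (A) holds.*
3. *For all $p\ge2$, $\sup_t\|\operatorname{curl}u_\pm\|_p\le Cp^{1+\varepsilon}$.*
4. *For some $t$, $\|u_+(t)\|_2\ne\|u_-(t)\|_2$.*

**Proof.** We use the symmetrization from [9]. If
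$$\partial_tw=\Delta w-\mathcal P\operatorname{div}(V\odot w), \tag{4.3}$$
then $u_\pm=V\pm w$ both solve (1.1) with $W=0$ and
$$f=\partial_tV-\Delta V+\mathcal P\operatorname{div}(V\otimes V+w\otimes w). \tag{4.4}$$
We construct $V$ so that (4.3) has a nonzero solution starting from zero.

*Step 1: a finite cascade.* Fix an integer $B\ge8$ with $B^\varepsilon>2$, and set
$$d_n=2^{B^n},\qquad r_n^{-2}=(\log d_n)^{1+\varepsilon},\qquad t_n=2^{-n},\qquad I_n=[t_{n+1},t_n],\qquad\kappa_n=d_{n+1}^{-5}.$$
Thus $d_{n+1}=d_n^B$. Define $\tau_n$ by
$$c_0e^{\gamma\tau_n}\,r_n^3\,\kappa_n\,d_n^{-1/8}=d_n^{-2}. \tag{4.5}$$
We consider $n\ge n_0$ with $n_0$ large. Then $e^{\gamma\tau_n}\le d_n^{5B}$ and $r_n^2\tau_n\le|I_n|$, and we may assume $t_{n_0}<T$ and $\rho r_n\le1$. With $\delta=\gamma/(20B)$ we have
$$e^{\delta\tau_n}\le d_n^{1/4}. \tag{4.6}$$

Fix $N\ge n_0$. For $t\le t_{N+1}$, let $V=0$ and $w=\kappa_Ne_1$. We define $V$ on $I_N,I_{N-1},\dots,I_{n_0}$ in turn. All objects will be $d_N$-periodic, and all constants will be independent of $n$ and $N$.

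On $I_n$ we take $V=\sum_{y\in\mathcal A_n}V_y$. Here $\mathcal A_n$ is a subset of a translate of $d_n\mathbb Z^2$, and $V_y$ is supported in $B_{\rho r_n}(y)$. Put $\Sigma_y=\frac2\pi\iint V_yw$. We shall prove by induction that
$$\sup_{I_n}\|w\|_{L^\infty}\le d_n^{-1},\qquad\tfrac12d_n^{-2}\le|\Sigma_y|\le2d_n^{-2},\qquad\iint|V_y||w|\le Cd_n^{-3/2}. \tag{4.7}$$
Let $\theta_n$ be the proportion of lattice points that belong to $\mathcal A_n$. We start with $\mathcal A_N=d_N\mathbb Z^2$, so that $\theta_N=1$.

*Step 2: choice of sites.* Let $n<N$, and assume (4.7) at the levels above $n$. Define the meromorphic function
$$F(x)=\sum_{y\in\mathcal A_{n+1}}\Sigma_y(x-y)^{-3}.$$
To each $y\in\mathcal A_{n+1}$ attach the square of side $d_{n+1}$ centred at $y$. Let $\mathcal G_n$ consist of the points $x$ of these squares for which
$$|x-y|\ge d_{n+1}d_n^{-1/25}\qquad\text{and}\qquad|F(x)|\ge\kappa_nd_n^{-1/8}.$$
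By (4.7), we also have $|F|\le C\kappa_nd_n^{3/25}\le\kappa_nd_n^{1/8}$ on $\mathcal G_n$.

To estimate the size of $\mathcal G_n$, consider
$$g(\zeta)=(d_{n+1}\zeta)^3F(y+d_{n+1}\zeta)/\Sigma_y.$$
This function is holomorphic in the unit disc, with $g(0)=1$ and $|g|\le C$ for $|\zeta|\le3/4$. The disc $|\zeta|\le3/4$ contains the rescaled square. Subharmonicity gives $\int_{|\zeta|\le3/4}\log|g|\ge0$. Hence the set where $\log|g|<-s$ has area at most $C/s$ in that disc.

It follows that $\mathcal G_n$ has density at least
$$\theta_{n+1}-\pi d_n^{-2/25}-C/\log d_n.$$
By averaging, some translate of $d_n\mathbb Z^2$ has at least this proportion of its points in $\mathcal G_n$. Let $\mathcal A_n$ be the set of those points. The losses are summable in $n$, so all these densities exceed $1/2$ when $n_0$ is large.

Let $h(t)=e^{(t-t_{n+1})\Delta}w(t_{n+1})$. Apply Duhamel's formula from time $t_{n+2}$, together with (1.5) and (4.7). For $x\in\mathcal G_n$, $|x'-x|\le1$ and $t\in I_n$, we get
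$$\big|h(t,x')-\overline{F(x)}\big|\le d_{n+2}^{-1}+Cd_{n+1}^{-3/2}\big(d_{n+1}d_n^{-1/25}\big)^{-4}\le\kappa_nd_n^{-2}. \tag{4.8}$$
For $n=N$ we put $F=\kappa_N$ and $\mathcal G_N=\mathbb R^2$, and the final bound in (4.8) is trivial.

*Step 3: amplification.* For $y\in\mathcal A_n$, apply Lemma 4.2 with
$$\tau=\tau_n,\qquad G=d_n^{-2}\big/\big(r_n^3|F(y)|\big).$$
This value of $G$ is allowed by (4.5). Let $O$ be the rotation that takes $e_1$ to the direction of $\overline{F(y)}$, and set
$$V_y(t,x)=r_n^{-1}O\,\Phi\big(s,O^{-1}(x-y)/r_n\big),\qquad s=(t-t_{n+1})/r_n^2.$$
Under this scaling $\Sigma$ is multiplied by $r_n^3$ and a phase. So the constant ambient field $\overline{F(y)}$ would give exactly $|\Sigma_y|=d_n^{-2}$.

The actual solution is
$$w=h+\sum_y\xi_y,\qquad\xi_y(t)=-\int_{t_{n+1}}^tK_{t-t'}*(V_y\odot w)\,dt'.$$
Thus $\xi_y$ is the response to the ambient field $h^y=h+\sum_{y'\ne y}\xi_{y'}$. Put
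$$Z=\sup_{y\in\mathcal A_n}\ \sup_{s\le\tau_n}e^{-(\gamma+\delta)s}\|w\|_{L^\infty(B_{\rho r_n}(y))}<\infty.$$
By (1.4), on $B_{\rho r_n}(y)$ we have
$$\sum_{y'\ne y}|\xi_{y'}|\le Cd_n^{-3}Ze^{(\gamma+\delta)s}.$$
Then (4.1) and (4.8) give $Z\le C(\kappa_nd_n^{1/8}+d_n^{-3}Z)$. Hence $Z\le C\kappa_nd_n^{1/8}$, and on the same ball
$$\big|h^y-\overline{F(y)}\big|\le C\kappa_nd_n^{-2}e^{(\gamma+\delta)s}.$$

By (4.5) and (4.6),
$$r_n^3\kappa_ne^{(\gamma+\delta)\tau_n}\le Cd_n^{-2+3/8}.$$
Applying (4.1) to $h^y-\overline{F(y)}$ shows that $\Sigma_y$ differs from its ideal value by at most $Cd_n^{-4+3/8}$. This proves the second bound in (4.7). The third follows from
$$\iint|V_y||w|\le Cr_n^3Ze^{(\gamma+\delta)\tau_n}\le Cd_n^{-3/2}.$$
Finally, (4.1) gives $\|\xi_y\|_{L^\infty}\le Cr_n^{-3}d_n^{-3/2}$ for $s\le\tau_n$, after which $\xi_y$ follows the heat flow. At any point, the sites other than the nearest one contribute at most $Cd_n^{-9/2}$, and $\|h\|_{L^\infty}\le d_{n+1}^{-1}$. This proves the first bound in (4.7).

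*Step 4: the limit $N\to\infty$.* Translate $(V,w)$ by a uniform random vector in the period cell. The resulting pair is homogeneous. Let $\partial^j$ be a derivative of parabolic order $j$, with time derivatives counted twice. On $I_n$, the support of $V$ has density at most $Cd_n^{-2}$. Therefore
$$\|\partial^jV\|_p\le C_jr_n^{-1-j}d_n^{-2/p}\le C_jp^{(1+\varepsilon)(1+j)/2}. \tag{4.9}$$
Parabolic regularity for (4.3) at scale $r_{n+1}$, together with (4.7), gives on $I_n$
$$\|\partial^jw\|_{L^\infty}\le C_jr_{n+1}^{-j}d_n^{-1}\le C_j'. \tag{4.10}$$

Hence the laws are tight in $C^\infty_{\rm loc}([0,t_{n_0}]\times\mathbb R^2)$. Any limit point is homogeneous, satisfies these bounds and has $V(0)=w(0)=0$. It solves (4.3), because the tail of the kernel in (1.4) is integrable.

Applying Step 2 once more with $n=n_0-1$ shows that
$$\mathbb P\big(|w(t_{n_0},0)|\ge c\big)\ge\tfrac12$$
for some $c>0$ independent of $N$. This event is closed, so the bound holds in the limit.

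*Step 5: separating the energies.* Let $t_*=t_{n_0}$. On $[t_*,T]$, set
$$V(t)=\vartheta_*(t)\,e^{(t-t_*)\Delta}w(t_*),$$
where $\vartheta_*$ is smooth, vanishes for $t\le t_*$ and is positive for $t>t_*$. Continue $w$ by (4.3). All derivatives of $V$ and $w$ are bounded on this interval. As $t\downarrow t_*$,
$$\frac{\|u_+(t)\|_2^2-\|u_-(t)\|_2^2}{4\vartheta_*(t)}=\frac{\langle V\cdot w\rangle}{\vartheta_*(t)}\longrightarrow\|w(t_*)\|_2^2>0.$$
This proves assertion 4.

Assertion 1 follows from (4.3) and (4.4). Assertion 2 follows from (4.9), (4.10) and (1.4). Assertion 3 follows from (4.9) and (4.10) with $j=1$. ∎

**Remark 4.2.**

1. Theorems 4.1 and 4.2 together show that the exponent $1$ in the criterion $\sup_t\|\omega\|_p\le Cp$ is sharp under (A).
2. The force (4.4) contains $\Delta V$, so its curl has heavier tails than the vorticity. We do not claim that (B) is optimal as a condition on $f$.
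3. The solutions $u_\pm$ are smooth with finite moments of every order, so they satisfy the mean energy balance with equality. Imposing an energy inequality therefore does not restore uniqueness.
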